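\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\F}{\mathbf{F}}
\newcommand{\sL}{s\mathcal{L}}
\newcommand{\sLpol}{s\mathcal{L}_{\mathrm{pol}}}
\newcommand{\CAlg}{\mathsf{CAlg}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\bS}{\overline{S}}
\newcommand{\barW}{\overline{W}}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lmm}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{varthm}{Theorem}
\renewcommand{\thevarthm}{\Alph{varthm}}
\theoremstyle{definition}
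\newtheorem{dfn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\title{Restricted Lie models for $p$-adic homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\F$ be the algebraic closure of $\F_p$. We prove that the $\infty$-category of connected $p$-complete spaces of finite type embeds fully faithfully into the $\infty$-category of connected simplicial restricted Lie algebras over $\F$ equipped with a linear functional on $\pi_1$. The weak equivalences are the ordinary ones. The model of a space $X$ is the completion of $X\otimes Q$ for a single Lie algebra $Q$, and $X$ is recovered as a component of the space of maps out of $Q$. Moreover, we characterize the models of simply connected spaces.

As an application, we attach to a simplicial set a simplicial restricted Lie algebra, given by generators and relations, whose completion is a complete invariant of nilpotent $p$-adic homotopy types of finite type.
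\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of D.~Quillen~\cite{Qui}, simply connected rational homotopy types have two algebraic models: differential graded cocommutative coalgebras and differential graded Lie algebras. The first model has good analogs at a prime $p$. M.~Mandell~\cite{Man} proved that the $E_\infty$-algebra of cochains with coefficients in $\F=\overline{\F}_p$ defines a fully faithful functor on nilpotent $p$-complete spaces of finite type. Versions with coalgebras are due to P.~Goerss~\cite{Goe} and to T.~Bachmann and R.~Burklund~\cite{BB}.

The second model has been missing. The natural candidates are simplicial restricted Lie algebras, which approximate spaces through the spectral sequence of A.~K.~Bousfield and E.~Curtis~\cite{BC}. N.~Konovalov~\cite{Kon} proved that they are Koszul dual to simplicial truncated coalgebras, and he recorded the existence of a Lie model for $p$-adic homotopy types as an open problem; see also~\cite{BR}, \cite{Ant}, and~\cite{Mor}. There are two well-known obstacles. The cochain algebra of a space is formally \'etale, so its Koszul dual vanishes~\cite{BR,BB}. Also, the Steenrod operation $P^0$ is the identity on the mod-$p$ cohomology of a space, whereas it is zero on the reduced cohomology of a restricted Lie algebra~\cite{Pri70}.

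The closest earlier results avoid these obstacles by changing the question. V.~Roca i Lucio~\cite{RiL} models spaces by absolute partition $\mathcal{L}_\infty$-algebras, with weak equivalences transferred from $E_\infty$-coalgebras or from simplicial sets in place of quasi-isomorphisms. I.~Mor~\cite{Mor} constructs a deformation with spaces as the generic fiber and simplicial restricted Lie algebras as the special fiber. In this paper we find $p$-adic homotopy theory inside the ordinary homotopy theory of simplicial restricted Lie algebras.

\subsection{Results}
Let $\sL$ be the $\infty$-category of simplicial restricted Lie algebras over $\F$, with the $\pi_*$-isomorphisms inverted. We write $\xi$ for the $p$-operation. Following~\cite{Kon}, an object is \emph{complete} if it is local for the homology isomorphisms, and $L_\xi$ denotes the completion functor. A space or a Lie algebra is \emph{of finite type} if its cohomology with coefficients in $\F$ is finite-dimensional in each degree.

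A \emph{polarized Lie algebra} is a connected complete $L\in\sL$ together with a linear functional $\chi\colon\pi_1(L)/\xi\to\F$. Equivalently, $\chi$ is a class in $H^2(L)$, or a map to the Eilenberg--MacLane Lie algebra $K=K(\F,1)$. Polarized Lie algebras form a full subcategory $\sLpol$ of $\sL_{/K}$. Its mapping space $\Map_\pol(L',L)$ is just the union of those components of $\Map_{\sL}(L',L)$ which preserve~$\chi$.

\begin{varthm}[Theorem~\ref{thm:realization}]\label{thm:A}
There is a polarized Lie algebra $Q$ of finite type such that the adjoint functors
$$\LL(X)=L_\xi(X\otimes Q),\qquad \RR(L)=\Map_\pol(Q,L)$$
between spaces and $\sLpol$ have the following property. For every connected space $X$ of finite type, the unit $X\to\RR\LL(X)$ is the Bousfield--Kan $p$-completion. Hence, for every space $Y$,
$$\Map_\pol(\LL(Y),\LL(X))\simeq\Map(Y,X^\wedge_p).$$
In particular, $\LL$ is fully faithful on connected $p$-complete spaces of finite type.
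\end{varthm}

Some extra datum such as $\chi$ is unavoidable. Indeed, a fully faithful functor to $\sL$ would send the point to the zero object, and maps out of the zero object carry no information.

We also point out that the homotopy groups of $\LL(X)$ are not those of $\Omega X$. The underlying space of a simplicial Lie algebra is a product of Eilenberg--MacLane spaces, so it cannot be $\Omega X$ in general; cf.~\cite{BR}. Theorem~\ref{thm:A} is the $p$-adic counterpart of the form given to Quillen's theory by U.~Buijs, Y.~F\'elix, A.~Murillo, and D.~Tanr\'e~\cite{BFMT}, in which the rational completion of a space is recovered from the Maurer--Cartan elements of its model. Our $Q$ plays the role of the Lie algebra generated by a Maurer--Cartan element.

Next, we describe the image of $\LL$. The cohomology of a polarized Lie algebra is a module over $H^*(K)$. A map in $\sLpol$ is a \emph{local equivalence} if it induces an isomorphism on cohomology after inverting any one class of $H^*(K)$ of positive even degree. An object $L$ of finite type is \emph{saturated} if $\Map_\pol(L,-)$ inverts the local equivalences between objects of finite type. It is \emph{\'etale} if, roughly speaking, $H^*(L)$ is free over $H^*(K)$ up to torsion, on generators fixed by $P^0$; see Definition~\ref{dfn:etale}.

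\begin{varthm}[Theorem~\ref{thm:image}]\label{thm:B}
The functor $\LL$ restricts to an equivalence between the $\infty$-category of simply connected $p$-complete spaces of finite type and the $\infty$-category of saturated \'etale polarized Lie algebras. The latter is the localization of the $\infty$-category of all \'etale polarized Lie algebras at the local equivalences.
\end{varthm}

The way around the obstacle $P^0=0$ is already visible in the cohomology of $X\otimes K$. Let $p$ be odd and $h\in H^*(X;\F_p)$. Then $P^0(h\chi)=0$, but
$$P^1(h\chi)=P^0(h)\chi^p=h\chi^p.$$
Thus the identity $P^0(h)=h$ reappears once $\chi$ is inverted. The idea of recovering a space from a localization of equivariant cohomology comes from Smith theory, in particular from~\cite{DW}. To make it work for mapping spaces, we show that the strict structure on the cochains of a Lie algebra, which is what forces $P^0=0$, disappears after localization.

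\begin{varthm}[Theorems~\ref{thm:corep} and~\ref{thm:nil}]\label{thm:C}
On connected complete Lie algebras of finite type, the functor
$$L\mapsto\Map_{E_\infty}(C^*(L),C^*(K))$$
is corepresented by a connected complete Lie algebra $Q$ of finite type. The map $\chi\colon Q\to K$ which corresponds to the identity is a local equivalence.
\end{varthm}

The algebra $C^*(Q)$ is an analog, for truncated algebras, of the value of the right adjoint to the forgetful functor from simplicial commutative rings to $E_\infty$-rings~\cite[Section~25.1.2]{SAG}. We choose $K=K(\F,1)$ because $H^*(K)$ has infinite depth. This gives a Hartogs lemma, by which $\RR$ inverts local equivalences, and Theorem~\ref{thm:A} is then reduced to Mandell's computation of the cochains of $K(\F_p,n)$.

\subsection{Applications}
By Theorem~\ref{thm:A}, every connected $p$-complete space of finite type is a component of a mapping space of simplicial restricted Lie algebras. The group $\pi_n(X^\wedge_p)$ is the set of homotopy classes of polarized maps $\LL(S^n)\to\LL(X)$ under $Q$, and the homotopy automorphisms of a $p$-complete $X$ are the polarized homotopy automorphisms of $\LL(X)$.

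The object $Q$ is defined by a universal property, but a space can also be recovered from a completely explicit Lie algebra. Represent $K$ by the simplicial vector space $\widetilde{\F}[S^1]$, which is $\F^n$ in degree $n$, with zero bracket and zero $p$-operation. For a simplicial set $X$, let $\EE(X)$ be the levelwise coproduct of copies of $K$ indexed by the simplices of $X$:
$$\EE(X)_n=\big\langle e_{x,1},\dots,e_{x,n}\ \ (x\in X_n)\ \big|\ [e_{x,i},e_{x,j}]=0,\ \ \xi(e_{x,i})=0\big\rangle.$$
The map to $\EE(\mathrm{pt})=K$ polarizes its completion.

\begin{varthm}[Theorem~\ref{thm:explicit}]\label{thm:D}
Let $X$ and $Y$ be connected simplicial sets of finite type. Then $\RR(L_\xi\EE(X))\simeq X^\wedge_p$. If $X$ and $Y$ are nilpotent, then the following are equivalent:
\begin{enumerate}
\item $X^\wedge_p\simeq Y^\wedge_p$;
\item $L_\xi\EE(X)$ and $L_\xi\EE(Y)$ are weakly equivalent;
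\item $\LL(X)$ and $\LL(Y)$ are weakly equivalent.
\end{enumerate}
The equivalences in (2) and (3) are not required to preserve polarizations.
\end{varthm}

\subsection{Organization}
In Section~\ref{sec:background} we recall what we need from~\cite{Kon} and study free truncated algebras as $E_\infty$-algebras. In Section~\ref{sec:point} we construct $Q$. In Section~\ref{sec:local} we finish the proof of Theorem~\ref{thm:C} and prove the Hartogs lemma. Theorems~\ref{thm:A}, \ref{thm:B}, and~\ref{thm:D} are proved in Section~\ref{sec:spaces}.

\subsection{Notation}
Throughout, $\F=\overline{\F}_p$, and (co)homology has coefficients in $\F$ unless stated otherwise. Limits, colimits, and tensor products are derived, except when they are applied levelwise to (co)simplicial objects. In particular, $X\otimes L$ is the colimit in $\sL$ of the constant diagram $L$ indexed by the space $X$.

Complexes are graded cohomologically, $\pi_i=H^{-i}$, and $M[1]$ is the suspension. A complex \emph{lies in} a range of degrees if its cohomology does. We write $\CAlg$ for the $\infty$-category of $E_\infty$-algebras over $\F$, and $\CAlg_B$ for algebras over $B$. Their cohomology carries Frobenius-semilinear operations $P^i$, $i\in\mathbf Z$, which satisfy the Cartan formula~\cite{May}. If $p=2$, then $P^i$ stands for $Sq^i$.

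A space $X$ is \emph{$p$-complete} if the map to its Bousfield--Kan completion $X^\wedge_p$ is an equivalence. If $X$ is nilpotent, then $X^\wedge_p$ is $p$-complete and $X\to X^\wedge_p$ is a homology isomorphism~\cite{BK}.

\section{Algebraic background}\label{sec:background}
In this section we collect the facts about Lie algebras that we use, and then we examine the cochains $S(n)$ of Eilenberg--MacLane Lie algebras. The main result is Lemma~\ref{lmm:cells}, which controls the $E_\infty$-maps out of $S(n)$.

\subsection{Simplicial restricted Lie algebras}
For $L\in\sL$ and $n\geq1$, the group $\pi_n(L)$ is a left module over the twisted polynomial ring $\F\{\xi\}$. For a module $M$, we write $K(M,n)$ for the abelian Lie algebra whose only homotopy group is $M$ in degree $n$. We put
$$K_n=K(\F,n-1),\quad n\geq1,\qquad\text{so that } K=K_2.$$
The chains of $L$ form a reduced simplicial cocommutative coalgebra $C_*(L)=\barW U^r(L)$. It is \emph{truncated}, that is, $x^p=0$ in the augmentation ideal of the dual algebra. The totalization of this dual cosimplicial algebra is an augmented $E_\infty$-algebra $C^*(L)$, with cohomology $H^*(L)$.

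We use the following results of~\cite{Kon}.
\begin{enumerate}
\item[(K1)] (Theorem~C and Section~5.3.) The complete objects form a reflective subcategory $\sL_\xi\subset\sL$, and $L_\xi$ preserves connected objects. The functor $C_*$ is an equivalence from $\sL_\xi$ to the $\infty$-category of reduced simplicial truncated coalgebras. The objects $K_n$ are complete.
\item[(K2)] (Section~4.2.) Reduced chains preserve colimits, and the K\"unneth formula holds. The object $K_n$ represents $\widetilde H^n$. If $\pi_i(L)=0$ for $i<n$, where $n\geq1$, then $\widetilde H^i(L)=0$ for $i\leq n$ and $H^{n+1}(L)=\Hom(\pi_n(L)/\xi,\F)$.
\item[(K3)] (Sections~4.2--4.5.) For connected $L$, the Postnikov truncation $L\to L^{\leq n}$ induces an isomorphism on $H^i$ for $i\leq n+1$. A fibration of connected objects with an Eilenberg--MacLane fiber has a functorial Serre spectral sequence.
\item[(K4)] (Section~4.2.) If $M$ is torsion-free, then $H_*(K(M,0))$ is the exterior algebra on $M/\xi M$, placed in degree one.
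\end{enumerate}
By (K2), the space $\Map(L,K)$ is discrete for connected $L$. This justifies the description of $\Map_\pol$ in the introduction.

\subsection{Free truncated algebras}
For a vector space $V$, let $S(V)=\Sym(V)/(v^p\mid v\in V)$. It is graded by polynomial degree, which we call \emph{weight}. If $V$ is finite-dimensional, then $S(V)$ is dual to the cofree truncated coalgebra $\Sym^{tr}(V^*)$.

Let $V(n)$ be the cosimplicial vector space whose normalization is $\F$ in degree $n$. We put
$$S(n)=\Tot S(V(n))=\bigoplus_{m\geq0}S^m(n),\qquad\bS(n)=\bigoplus_{m\geq1}S^m(n),$$
and we write $\iota_n\in H^n(S^1(n))$ for the fundamental class. Then $S(0)=\F[x]/x^p$. For $n\geq1$, the coalgebra $\Sym^{tr}(V(n)^*)$ represents $\widetilde H^n$, so it corresponds to $K_n$ under (K1), and $S(n)\simeq C^*(K_n)$. A scalar $a\in\F^\times$ acts on $S(n)$, multiplying $S^m(n)$ by $a^m$. Since Steenrod operations are natural and semilinear, they multiply weights by $p$.

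Let $G$ be a non-unital cosimplicial commutative algebra in which all $p$-th powers vanish. A cocycle representing $c\in H^n(\Tot G)$, $n\geq1$, defines a map $\bS(n)\to\Tot G$, and we say that this map \emph{classifies} $c$. Its homotopy class as an $E_\infty$-map depends only on $c$. Indeed, two representatives extend to a cylinder on $V(n)$, and $S$ preserves cosimplicial homotopy equivalences. If $G$ is weight-graded and $c$ has weight one, the same holds for graded maps. By (K1), a map from a finite product of objects $K_{n_i}$ to $K_n$ induces on cochains the map classifying the corresponding class.

Write $St^a$ for the operation $P^b$ or $\beta P^b$ of degree $a$. A sequence $I=(a_1,\dots,a_s)$ of positive integers which are degrees of such operations is \emph{admissible} if $a_i\geq pa_{i+1}$ for all $i$. Its \emph{excess} is $a_1-(p-1)(a_2+\dots+a_s)$.

\begin{thm}[Priddy~\cite{Pri73}; see {\cite[Section~6.1]{Kon}}]\label{thm:priddy}
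For $n\geq1$, the algebra $H^*(S(n))$ is free graded-commutative (polynomial if $p=2$) on $\iota_n$ and the classes $St^I\iota_n$, where $I$ is non-empty and admissible of excess less than $(p-1)n$.
\end{thm}

\begin{cor}\label{cor:priddy}
\leavevmode
\begin{enumerate}
\item For $n\geq1$, the complex $S^m(n)$ lies in degrees $\geq m/p$.
\item The algebra $H^*(K)$ contains an infinite regular sequence of classes of positive even degree.
\item Let $d\geq2$ be even and $i=p^r$, $r\geq1$. For $m\geq2$, the map $S(id)\to S(d)$ classifying $\iota_d^i$ vanishes on the cohomology of $S^m(id)$ in degrees less than $id+i$.
\end{enumerate}
\end{cor}

\begin{proof}
If $I$ has length $s$, then $St^I\iota_n$ has weight $p^s$ and degree at least $p^{s-1}$. This proves (1).

For (2), take the polynomial generators $\beta P^{p^j}\cdots P^pP^1\beta P^0\iota_2$ if $p$ is odd. If $p=2$, take the squares of the generators $Sq^{2^j}\cdots Sq^2Sq^1\iota_2$.

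In (3), products of generators have degree at least $2id$. So we only have to consider classes $St^I\iota_{id}$ whose last entry $a$ satisfies $0<a<i$. By the Cartan formula, $St^a$ kills $p^r$-th powers of classes of even degree.
\end{proof}

\begin{lmm}\label{lmm:basechange}
Let $V$ be a finite sum of objects $V(n)$ with $n\geq1$. Let $V\to V'$ be an injection into an acyclic cosimplicial vector space which is finite-dimensional in each degree. Then $\Tot S(V')\simeq\F$, and for every cosimplicial $S(V)$-module $M$ the map
$$\Tot M\otimes_{\Tot S(V)}\Tot S(V')\to\Tot\big(M\otimes_{S(V)}S(V')\big)$$
is an equivalence. In particular, $\F\otimes_{S(n)}\F\simeq S(n-1)$ as weight-graded $E_\infty$-algebras.
\end{lmm}

\begin{proof}
The first claim holds because $V'$ is contractible. The algebra $S(V')$ is levelwise free over $S(V)$. Therefore both sides are exact in $M$, and by the Eilenberg--Zilber theorem the map compares $|\Tot B_\bullet|$ with $\Tot|B_\bullet|$, where $B_\bullet$ is the two-sided bar construction.

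If $M=\F$, then $B_\bullet$ splits by weight and is $m$-skeletal in weight $m$, so the map is an equivalence. By the K\"unneth formula, the same holds whenever the augmentation ideal $I\subset S(V)$ acts by zero. Hence it holds for each quotient $M/I^jM$.

The ideal $I$ is nilpotent in each cosimplicial degree. So $I^jM$ vanishes below some cosimplicial degree $c_j$, and $c_j\to\infty$. For the module $I^jM$ both sides lie in degrees $\geq c_j$; on the left this is because $\Tot I$ lies in positive degrees. Thus the cone of the map is zero.

For the last claim, take $V=V(n)$ and $V'$ with $V'/V=V(n-1)$.
\end{proof}

\subsection{Graded algebras}
By a \emph{graded algebra} we mean a non-unital $E_\infty$-algebra $G=(G_m)_{m\geq1}$ in complexes graded by positive weights. An example is $\bS(n)$. A graded algebra is the limit of its quotients $G_{\leq m}$, and there are fiber sequences
$$G_m\to G_{\leq m}\to G_{\leq m-1}.$$
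A graded algebra concentrated in a single weight $m$ is the same thing as a complex. Maps from $G$ into it are maps out of the weight $m$ part $\cot_m(G)$ of the cotangent fiber, that is, of the derived indecomposables.

The \emph{Segre product} is defined by $(G'\boxtimes G)_m=G'_m\otimes G_m$. For $E\in\CAlg$, let $\underline E$ be the graded algebra which is $E$ in every positive weight. By adjunction,
\begin{equation}\label{eq:adjunction}
\Map_{\CAlg}(S(n),E)\simeq\Map^\gr(\bS(n),\underline E).
\end{equation}
The null map corresponds to the composite $S(n)\to\F\to E$.

\begin{lmm}\label{lmm:cells}
There are connective complexes $W_m$, $m\geq1$, with $\cot_m\bS(n)\simeq W_m[-n]$ for all $n\geq0$. They have the following properties:
\begin{enumerate}
\item the homotopy groups of $\bigoplus_mW_m$ are finite-dimensional, and so the connectivity of $W_m$ tends to infinity;
\item $W_1=\F$, and $\pi_0W_m=0$ for $m\geq2$;
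\item $\pi_1W_p=\F$, and $\pi_1W_m=0$ for $m\neq p$.
\end{enumerate}
\end{lmm}

\begin{proof}
Put $W_m=\cot_m\bS(0)$. The cotangent fiber preserves suspensions, so the first claim follows from Lemma~\ref{lmm:basechange}. The $E_\infty$-algebra $S(0)=\F[x]/x^p$ is almost of finite presentation over $\F$, so its cotangent complex is almost perfect~\cite[7.2.4.31 and 7.4.3.18]{HA}. This gives (1).

The map from the free $E_\infty$-algebra on $x$ to $\F[x]$ has a $2$-connective cofiber. Hence the cotangent fiber of $\F[x]$ has $\pi_0=\F$ and $\pi_1=0$, see~\cite[7.4.3.2]{HA}. Now (2) and (3) follow from $S(0)=\F[x]\otimes_{\F[y]}\F$, where $y=x^p$ has weight~$p$.
\end{proof}

\begin{rmk}\label{rmk:tower}
The space $\Map^\gr(\bS(n),G)$ is the limit of the tower
$$M_m=\Map^\gr(\bS(n),G_{\leq m}).$$
The fiber of $M_m\to M_{m-1}$ over the null map is $F_m=\Map(W_m[-n],G_m)$. If $F_m$ is contractible for all $m>m_0$, then so is the fiber of $\Map^\gr(\bS(n),G)\to M_{m_0}$ over the null map. A scalar $a\in\F^\times$ acts on the tower through $\bS(n)$, and it acts on $\pi_*F_m$ by $a^m$.
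\end{rmk}

\section{The Lie model of a point}\label{sec:point}
In this section we construct $Q$. In Section~\ref{sec:towers} we prove an Eilenberg--Moore theorem and a convergence statement for towers. In Section~\ref{sec:corep} we combine them with an argument in the style of Brown's representability theorem.

\subsection{Fibers and towers}\label{sec:towers}

\begin{prop}\label{prop:EM}
Let $L$ be complete, let $G$ be a finite product of objects $K_n$ with $n\geq2$, and let $F$ be the fiber of a map $L\to G$. Then $F$ is complete and
$$C^*(L)\otimes_{C^*(G)}\F\simeq C^*(F).$$
If $L$ is of finite type, then so is $F$.
\end{prop}

\begin{proof}
By (K1), the fiber is complete and can be computed among reduced simplicial truncated coalgebras. For the model structure of~\cite[Section~3.2]{Kon}, the functor $\Sym^{tr}$ is right Quillen. Represent the map by $C\to\Sym^{tr}(V^*)$, where $C$ is fibrant and $V$ is a sum of objects $V(n)$ with $n\geq2$. Choose $V\to V'$ as in Lemma~\ref{lmm:basechange}, with $V'$ zero in cosimplicial degree $0$.

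Then $\Sym^{tr}(V'^*)\to\Sym^{tr}(V^*)$ is a fibration with a contractible source, so the strict pullback to $C$ computes the fiber. The dual of this pullback is $C^*\otimes_{S(V)}S(V')$, and Lemma~\ref{lmm:basechange} applies. The last claim follows from the bar construction, since $\widetilde C^*(G)$ is of finite type and lies in degrees $\geq2$.
\end{proof}

\begin{dfn}
The class of \emph{elementary} objects of $\sL$ is the smallest class which contains $0$ and all connected fibers of maps from an elementary object to a finite product of objects $K_n$, $n\geq2$.
\end{dfn}

An elementary object is connected, complete, and of finite type. Its homotopy groups are finite-dimensional, and $\xi$ acts on them nilpotently. If $L$ is elementary and $n\geq2$, then so is $L\times K_n$, the fiber of the zero map $L\to K_{n+1}$.

Let $R=\F\{\{\xi\}\}$ be the ring of twisted power series.

\begin{lmm}\label{lmm:module}
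Let $M$ be a finitely generated $R$-module and $n\geq0$. Then $K(M,n)$ is of finite type, and $\colim_aH^*(K(M/\xi^a,n))\cong H^*(K(M,n))$.
\end{lmm}

\begin{proof}
The module $M$ is a finite sum of copies of $R$ and of modules $R/\xi^a$. The restricted enveloping algebra of $R/\xi^a$ is $\F[e]/e^{p^a}$. Its cohomology is of finite type, and the transition maps in $a$ are isomorphisms in degrees $\leq1$ and vanish in higher degrees. Together with (K4) and the K\"unneth formula, this settles the case $n=0$.

For $n>0$, the object $K(M,n)$ is the realization of the bar construction $[s]\mapsto K(M,n-1)^s$. By (K2), its spectral sequence gives the inductive step.
\end{proof}

\begin{prop}\label{prop:tower}
Let $\dots\to L_2\to L_1$ be a tower of elementary objects such that $\colim_rH^i(L_r)$ is finite-dimensional for every $i$. Then $L=\lim_rL_r$ is connected and complete, and $\colim_rC^*(L_r)\simeq C^*(L)$.
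\end{prop}

\begin{proof}
Limits are exact on towers of finite-dimensional vector spaces. Hence $\pi_nL=\lim_r\pi_nL_r$, and $L$ is connected. It is complete by (K1). By (K3), it suffices to show for each $n$ that $L^{\leq n}$ is of finite type and $\colim_rH^*(L_r^{\leq n})\cong H^*(L^{\leq n})$. We use induction on $n$, the case $n=0$ being trivial.

Put $M_r=\pi_nL_r$ and $M=\pi_nL$. The Serre spectral sequence gives exact sequences
$$H^{n+1}(L_r)\to\Hom(M_r/\xi,\F)\to H^{n+2}(L_r^{\leq n-1}).$$
The colimits of the outer terms are finite-dimensional. Therefore $M/\xi=\lim_rM_r/\xi$ is finite-dimensional, and hence so is each $M/\xi^a=\lim_rM_r/\xi^a$.

A tower of finite-dimensional vector spaces with a finite-dimensional limit is pro-constant. Since each $M_r$ is killed by a power of $\xi$, it follows that the towers $\{M_r\}$ and $\{M/\xi^a\}$ are pro-isomorphic. In particular, $M$ is $\xi$-adically complete, and so it is finitely generated over $R$.

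By Lemma~\ref{lmm:module}, we get $\colim_rH^*(K(M_r,n))\cong H^*(K(M,n))$, and this is of finite type. It remains to compare the Serre spectral sequences of $L_r^{\leq n}\to L_r^{\leq n-1}$ and $L^{\leq n}\to L^{\leq n-1}$.
\end{proof}

\subsection{Corepresentability}\label{sec:corep}
We call a functor $T$ from $\sL_\xi$ to spaces \emph{exact} if $T(0)\simeq *$ and $T$ preserves the fiber sequences of Proposition~\ref{prop:EM}. Such a functor preserves products with $K_n$, so $\pi_0T(K_n)$ is an $\F$-vector space. A point $t\in T(L)$ defines linear maps
$$\theta_t\colon\widetilde H^n(L)\to\pi_0T(K_n),\qquad c\mapsto c_*(t).$$

\begin{lmm}\label{lmm:brown}
Let $T$ be exact, and suppose that $\pi_0T(K_n)$ is finite-dimensional for $n\geq2$. Then there are a tower of elementary objects $L_r$ and a point $(t_r)\in\lim_rT(L_r)$ such that $\colim_r\widetilde H^n(L_r)\to\pi_0T(K_n)$ is bijective for $n\geq2$.
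\end{lmm}

\begin{proof}
Start with $L_1=0$. Given $(L_r,t_r)$, choose bases of the kernels of $\theta_{t_r}$ in degrees $2\leq n\leq r+1$. They define a map $L_r\to G$ to a finite product of objects $K_n$. This map is surjective on $\pi_1$, since the chosen classes of degree $2$ are linearly independent. So its fiber $F$ is elementary, and $t_r$ lifts to $T(F)$.

Put $L_{r+1}=F\times K_{r+1}^e$, where $e=\dim\pi_0T(K_{r+1})$. Define $t_{r+1}$ by this lift and a basis of $\pi_0T(K_{r+1})$. In degree $n$, the map $\theta_{t_r}$ is then surjective for $r\geq n$, and its kernel dies in $L_{r+1}$.
\end{proof}

For the rest of the paper, we put
$$B=C^*(K)=S(2),\qquad T(L)=\Map_{\CAlg}(C^*(L),B).$$
The maps here are \emph{not} required to preserve augmentations. The functor $T$ is exact by Proposition~\ref{prop:EM}. The algebra $B$ is of finite type and lies in degrees $\geq0$, with $H^0(B)=\F$ and $H^1(B)=0$.

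\begin{lmm}\label{lmm:finite}
The vector spaces $\pi_0T(K_n)$ are finite-dimensional, and $T(K_1)$ is contractible.
\end{lmm}

\begin{proof}
We apply~\eqref{eq:adjunction} and Remark~\ref{rmk:tower} to $\pi_0T(K_n)=\pi_1T(K_{n+1})$. By Lemma~\ref{lmm:cells}, the fibers $F_m=\Map(W_m[-n-1],B)$ are contractible for large $m$, and each $\pi_1F_m$ is finite-dimensional. So $\pi_0T(K_n)$ has a finite $\F^\times$-stable filtration whose quotients are equivariant subquotients of the groups $\pi_1F_m$.

Every scalar is an $m$-th power, so an $\F^\times$-stable subgroup of $\pi_1F_m$ is a vector subspace. Hence chains of subspaces in $\pi_0T(K_n)$ have bounded length. This proves the first claim.

By Lemma~\ref{lmm:basechange}, we have $\Omega T(K_1)\simeq\Map_{\CAlg}(\F[x]/x^p,B)$. This space is contractible, because the connective cover of $B$ is $\F$. It remains to show that $T(K_1)$ is connected.

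In the tower for $T(K_1)$, Lemma~\ref{lmm:cells} shows that $F_1$ is the classifying space of the group $\F$, that $F_p$ is the discrete set $\F$, and that all other fibers are contractible. Thus $M_{p-1}\simeq F_1$ and $\pi_1M_p=\pi_1T(K_1)=0$. Therefore the connecting map
$$\delta\colon\F=\pi_1M_{p-1}\to F_p=\F$$
is non-zero. By equivariance, $\delta(a)=a^p\delta(1)$, so $\delta$ is surjective. Hence $M_p$ is connected, and then so is $T(K_1)$.
\end{proof}

\begin{thm}\label{thm:corep}
There are a connected complete Lie algebra $Q$ of finite type and an $E_\infty$-map $q\colon C^*(Q)\to B$ such that
$$\Map_{\sL}(Q,L)\to\Map_{\CAlg}(C^*(L),B),\qquad g\mapsto q\circ g^*,$$
is an equivalence for every connected complete $L$ of finite type.
\end{thm}

\begin{proof}
Apply Lemma~\ref{lmm:brown} to $T$, and let $Q$ be the limit of the resulting tower. By Proposition~\ref{prop:tower}, the algebra $C^*(Q)$ is the colimit of the cochains of the tower. So the points $t_r$ define $q\in T(Q)$, and $\theta_q$ is bijective in degrees $n\geq2$. In particular, $Q$ is of finite type.

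The transformation $\Map(Q,-)\to T$ is thus bijective on $\pi_0$ at each $K_n$, $n\geq2$, and both functors are contractible at $K_1$. Since $K_n=\Omega K_{n+1}$, it is an equivalence at every $K_n$. By exactness, it is an equivalence at every elementary object.

Finally, let $L$ be connected, complete, and of finite type. Apply Lemma~\ref{lmm:brown} to the functor $\Map(L,-)$. We obtain a map $L\to\lim_rL_r$ with $L_r$ elementary and $\colim_rC^*(L_r)\simeq C^*(L)$. By Proposition~\ref{prop:tower}, this is a homology isomorphism between complete objects, and hence an equivalence. Both $\Map(Q,-)$ and $T$ preserve this limit, and the theorem follows.
\end{proof}

\begin{dfn}
We polarize $Q$ by the map $\chi\colon Q\to K$ which corresponds to $\mathrm{id}_B\in T(K)$. We fix a homotopy $q\circ\chi^*\simeq\mathrm{id}_B$, and we put $\RR(L)=\Map_\pol(Q,L)$.
\end{dfn}

Passing to fibers over $\chi$ in Theorem~\ref{thm:corep}, we get a natural equivalence
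\begin{equation}\label{eq:R}
\RR(L)\simeq\Map_{\CAlg_B}(C^*(L),B)
\end{equation}
for every polarized Lie algebra $L$ of finite type.

\section{Local equivalences}\label{sec:local}
A graded $H^*(K)$-module is \emph{torsion} if it vanishes after inverting any one homogeneous class of positive even degree. A $B$-module is torsion if its cohomology is, and a map of $B$-modules is a \emph{local equivalence} if its cone is torsion. In this section we prove that $\chi\colon Q\to K$ is a local equivalence and that $\RR$ inverts local equivalences.

\subsection{Nilpotence}
Let $\mu\colon\bS(a+b)\to\bS(a)\boxtimes\bS(b)$ be the graded map classifying $\iota_a\otimes\iota_b$. For graded maps $h\colon\bS(a)\to G'$ and $g\colon\bS(b)\to G$, we put
$$h*g=(h\boxtimes g)\circ\mu\colon\bS(a+b)\to G'\boxtimes G.$$
We say that $g$ \emph{vanishes through weight $m$} if its composite with $G\to G_{\leq m}$ is null. In that case $h*g$ also vanishes through weight $m$.

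\begin{lmm}\label{lmm:layer}
Let $m\geq2$. Suppose that $g$ vanishes through weight $m-1$, that $G_m$ lies in degrees $\geq0$, and that $h$ is zero on the cohomology of $S^m(a)$ in degrees $\leq a+b$. Then $h*g$ vanishes through weight $m$.
\end{lmm}

\begin{proof}
By the first assumption, the map $\bS(b)\to G_{\leq m}$ factors as
$$\bS(b)\to W_m[-b]\xrightarrow{\gamma}G_m\to G_{\leq m},$$
where the two middle algebras are concentrated in weight $m$. Therefore the truncation of $h*g$ factors through $\bS(a)\boxtimes W_m[-b]$, which is again concentrated in weight $m$. So it is determined by a map of complexes
$$W_m[-a-b]\to S^m(a)\otimes W_m[-b]\xrightarrow{h_m\otimes\gamma}G'_m\otimes G_m.$$
We work over a field, so it suffices to show that this map is zero on cohomology.

A class in the source has degree at most $a+b$. Write its image in the middle term as a sum of homogeneous tensors $u\otimes w$. If $w$ has negative degree, then $\gamma(w)=0$. Otherwise $u$ has degree at most $a+b$, and $h(u)=0$.
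\end{proof}

\begin{thm}\label{thm:nil}
Let $y\in H^d(Q)$, where $d$ is positive and even, and let $z\in H^n(Q)$ satisfy $q(z)=0$. Then $y^jz=0$ for some $j$. In particular, $\chi^*\colon B\to C^*(Q)$ and $q\colon C^*(Q)\to B$ are local equivalences.
\end{thm}

\begin{proof}
We may assume that $n\geq2$. By Theorem~\ref{thm:corep}, the classes $y$ and $z$ correspond to $E_\infty$-maps $S(d)\to B$ and $f\colon S(n)\to B$, with $f(\iota_n)=q(z)=0$. The class $y^jz$ corresponds to a map which factors through the composite
\begin{equation}\label{eq:product}
S(jd+n)\xrightarrow{\ \iota_d^j\otimes\iota_n\ }S(d)\otimes S(n)\xrightarrow{1\otimes f}S(d)\otimes B.
\end{equation}
We show that~\eqref{eq:product} is null for some $j$.

Let $S(d)^{[j]}$ be the graded algebra which is $S^{jm}(d)$ in weight $m$, and let $h_j\colon\bS(jd)\to S(d)^{[j]}$ classify $\iota_d^j$. Regard $f$ as a graded map to $\underline B$, and put
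$$G^j=S(d)^{[j]}\boxtimes\underline B,\qquad f_j=h_j*f\colon\bS(jd+n)\to G^j.$$
The map~\eqref{eq:product} factors through $f_j$ with the weights forgotten. So it suffices to find $j$ such that $f_j$ is null.

We observe that $f_{i+j}$ is homotopic to $h_i*f_j$ followed by the multiplication $S(d)^{[i]}\boxtimes G^j\to G^{i+j}$. Indeed, both maps are the composite of $1\boxtimes f$ with a map
$$\bS((i+j)d+n)\to S(d)^{[i+j]}\boxtimes\bS(n)$$
classifying $\iota_d^{i+j}\otimes\iota_n$.

Since $f(\iota_n)=0$, the map $f_1$ vanishes through weight $1$. Suppose that $f_j$ vanishes through weight $m-1$, where $m\geq2$. Choose a power $i$ of $p$ with $i>jd+n$. By Corollary~\ref{cor:priddy}(3), Lemma~\ref{lmm:layer} applies to $h_i$ and $f_j$, so $f_{i+j}$ vanishes through weight $m$. After finitely many steps, we find $j$ such that $f_j$ vanishes through weight
$$m_0=p(d+n).$$

The point of using the algebras $G^j$ is that the higher weights cause no trouble, whatever $j$ is. Let $m>m_0$. By Corollary~\ref{cor:priddy}(1), the complex $G^j_m$ lies in degrees $\geq jm/p>j(d+n)$, whereas $W_m[-jd-n]$ lies in degrees $\leq jd+n$. Hence $\Map(W_m[-jd-n],G^j_m)$ is contractible, and $f_j$ is null by Remark~\ref{rmk:tower}.

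For the last claim, note that $H^*(Q)=H^*(K)\oplus\ker(q)$ as an $H^*(K)$-module, and we have just shown that $\ker(q)$ is torsion.
\end{proof}

\subsection{A Hartogs lemma}
A $B$-module $E$ is \emph{local} if $\Map_B(M,E)$ is contractible for every torsion module $M$. Inverting a class is a telescope, so torsion modules are closed under shifts, colimits, and tensor products with arbitrary modules. Therefore the reflection onto local modules is compatible with the tensor product, and it passes to $E_\infty$-algebras~\cite[2.2.1.9]{HA}. Thus, if $E$ is a local $B$-algebra, then $\Map_{\CAlg_B}(-,E)$ inverts local equivalences.

\begin{lmm}\label{lmm:hartogs}
Let $N$ be a torsion $H^*(K)$-module and let $P$ be a free one. Then $\Ext^s_{H^*(K)}(N,P)=0$ for all $s$. Consequently, every $B$-module with free cohomology is local.
\end{lmm}

\begin{proof}
Let $x_1,x_2,\dots$ be the regular sequence of Corollary~\ref{cor:priddy}(2), and let $J=(x_1,\dots,x_r)$. If $JN=0$, then $\Ext^s(N,P)=0$ for $s<r$, by the usual induction along the regular sequence.

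In general, $N$ is the union of its submodules killed by $J^a$, $a\geq1$, and the successive quotients are killed by $J$. Complexes lying in degrees $\geq r$ are closed under extensions and limits, so again $\Ext^s(N,P)=0$ for $s<r$. Here $r$ is arbitrary, which proves the first claim. The second follows from the universal coefficient spectral sequence, which converges conditionally and has zero second page.
\end{proof}

Combining the lemma with~\eqref{eq:R}, we obtain the following statement.

\begin{cor}\label{cor:inverts}
The functor $\RR$ inverts local equivalences between polarized Lie algebras of finite type.\qed
\end{cor}

\section{\texorpdfstring{$p$}{p}-adic homotopy types}\label{sec:spaces}
In this section we prove Theorems~\ref{thm:A}, \ref{thm:B}, and~\ref{thm:D}. First, in Section~\ref{sec:cochains}, we recall Mandell's results in the form that we need.

\subsection{Cochains of spaces}\label{sec:cochains}
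We use two theorems from~\cite{Man}. For the first, see also~\cite[Section~2.2]{DAG}.
\begin{enumerate}
\item[(M1)] Let $A_n$ be the free $E_\infty$-algebra on a class $\iota$ of degree $n\geq1$. Then $C^*(K(\F_p,n))$ is the pushout of the augmentation $A_n\to\F$ along the map $A_n\to A_n$ given by $\iota\mapsto\iota-P^0\iota$.
\item[(M2)] Suppose that $E\in\CAlg$ is of finite type and lies in degrees $\geq0$, with $H^0(E)=\F$ and $H^1(E)=0$. If $H^*(E)$ is spanned by classes fixed by $P^0$, then $E\simeq C^*(X)$ for a simply connected $p$-complete space $X$ of finite type.
\end{enumerate}
The next lemma is a standard consequence of (M1). Part~(1) is Mandell's theorem if $X$ is nilpotent.

\begin{lmm}\label{lmm:AS}
Let $X$ be a connected space of finite type.
\begin{enumerate}
\item The evaluation map $X\to\Map_{\CAlg}(C^*(X),\F)$ is the $p$-completion of $X$.
\item Let $E\to E'$ be a map in $\CAlg$ which is surjective on cohomology, and suppose that $P^0$ is nilpotent on the kernel in each degree. Then
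$$\Map_{\CAlg}(C^*(X),E)\simeq\Map_{\CAlg}(C^*(X),E').$$
\end{enumerate}
\end{lmm}

\begin{proof}
Let $X=K(\F_p,n)$. By (M1), the space $\Map(C^*(X),E)$ is the fiber of a self-map of $\Omega^\infty E[n]$ which acts by $1-P^0$ on homotopy groups. For $E=\F$, part~(1) follows from the Artin--Schreier sequence. In part~(2), the operation $1-P^0$ has the same kernel and cokernel on $H^*(E)$ and on $H^*(E')$. So we get an isomorphism on $\pi_i$, $i\geq1$, at the base point. This suffices, because the spaces for $n$ are the loop spaces of those for $n+1$.

By the Eilenberg--Moore theorem, both parts extend to connected spaces with finitely many non-zero homotopy groups, all of them finite $p$-groups. In general, let $X_s$ be the $s$-th Postnikov truncation of the $s$-th stage of the Bousfield--Kan tower of $X$. These spaces are of the kind just considered, $X^\wedge_p=\lim_sX_s$, and $C^*(X)=\colim_sC^*(X_s)$, see~\cite[Chapter~III, Section~6]{BK}. Passing to the limit proves the lemma.
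\end{proof}

\subsection{Realization}
For a space $X$ and a polarized Lie algebra $L$, the object $X\otimes L$ is connected, and its completion is polarized by $X\otimes L\to L\to K$. In particular, $\LL(X)=L_\xi(X\otimes Q)$ defines a left adjoint to $\RR$. By (K2),
\begin{equation}\label{eq:tensor}
\widetilde C_*(X\otimes L)\simeq C_*(X)\otimes\widetilde C_*(L).
\end{equation}

\begin{prop}\label{prop:realization}
Let $L$ be a polarized Lie algebra of finite type such that $L\to K$ is a local equivalence. For connected spaces $X$ of finite type, there is a natural equivalence
$$\RR(L_\xi(X\otimes L))\simeq\Map_{\CAlg}(C^*(X),\F)\simeq X^\wedge_p.$$
\end{prop}

\begin{proof}
By~\eqref{eq:tensor}, the object $X\otimes L$ is of finite type. Since $X$ is of finite type, the cotensor $C^*(L)^X$ is $C^*(X)\otimes C^*(L)$. The functor $C^*$ takes colimits to limits of augmented algebras, so there is a pullback of $B$-algebras
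$$C^*(X\otimes L)\simeq\big(C^*(X)\otimes C^*(L)\big)\times_{C^*(X)}\F.$$
Here $B$ acts on $C^*(X)$ and on $\F$ through its augmentation, so these two modules are torsion. Therefore both maps in the natural zigzag
\begin{equation}\label{eq:zigzag}
C^*(X\otimes L)\to C^*(X)\otimes C^*(L)\leftarrow C^*(X)\otimes B
\end{equation}
are local equivalences. By~\eqref{eq:R} and Lemma~\ref{lmm:hartogs}, we get
$$\RR(L_\xi(X\otimes L))\simeq\Map_{\CAlg_B}(C^*(X)\otimes B,B)\simeq\Map_{\CAlg}(C^*(X),B).$$
The operation $P^0$ vanishes on $\widetilde H^*(K)$. So Lemma~\ref{lmm:AS}, applied to the augmentation $B\to\F$, finishes the proof.
\end{proof}

\begin{thm}\label{thm:realization}
For every connected space $X$ of finite type, the unit $X\to\RR\LL(X)$ is the $p$-completion of $X$. Consequently, $\Map_\pol(\LL(Y),\LL(X))\simeq\Map(Y,X^\wedge_p)$ for every space $Y$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:nil}, Proposition~\ref{prop:realization} applies to $L=Q$. We must check that it identifies the unit with the evaluation map. On the $\infty$-category of connected spaces of finite type, both are natural transformations from the functor $X\mapsto X$ to the functor $X\mapsto\Map(C^*(X),\F)$. The first functor is corepresented by the point, and the second is contractible at the point. By the Yoneda lemma, the two transformations are homotopic. The last claim follows by adjunction.
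\end{proof}

\subsection{The essential image}
For a polarized Lie algebra $L$, the ring $H^*(L)[\chi^{-1}]$ is the cohomology of the $E_\infty$-algebra $C^*(L)[\chi^{-1}]$. So it carries an operation $P^0$, which need not vanish.

\begin{dfn}\label{dfn:etale}
A polarized Lie algebra $L$ of finite type is \emph{\'etale} if there are a graded $\F_p$-vector space $H=\bigoplus_{n\geq0}H^n$ of finite type, with $H^0=\F_p$ and $H^1=0$, and a map of $H^*(K)$-modules
$$\phi\colon H^*(L)\to H\otimes_{\F_p}H^*(K)$$
such that
\begin{enumerate}
\item the kernel and the cokernel of $\phi$ are torsion;
\item $P^0$ fixes every element of $H$, regarded via $\phi$ as an element of $H^*(L)[\chi^{-1}]$.
\end{enumerate}
\end{dfn}

\begin{thm}\label{thm:image}
If $X$ is a simply connected $p$-complete space of finite type, then $\LL(X)$ is saturated and \'etale. If $L$ is \'etale, then $\RR(L)$ is a simply connected $p$-complete space of finite type, and the counit $\LL\RR(L)\to L$ is a local equivalence. Consequently, Theorem~\ref{thm:B} holds.
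\end{thm}

\begin{proof}
We have $\Map_\pol(\LL(X),-)\simeq\Map(X,\RR(-))$, so $\LL(X)$ is saturated by Corollary~\ref{cor:inverts}. By~\eqref{eq:zigzag} and Theorem~\ref{thm:nil}, the composite
\begin{equation}\label{eq:etale}
C^*(\LL(X))\to C^*(X)\otimes C^*(Q)\xrightarrow{1\otimes q}C^*(X)\otimes B
\end{equation}
is a local equivalence of $B$-algebras. Hence $\LL(X)$ is \'etale, with $H=H^*(X;\F_p)$.

Now let $L$ be \'etale, and put $E=H\otimes_{\F_p}B$. By Lemma~\ref{lmm:hartogs},
$$\Ext^s_{H^*(K)}(H^*(L),H^*(E))\cong\Ext^s_{H^*(K)}(H^*(E),H^*(E))=0,\qquad s>0.$$
So $\phi$ is realized by a map of $B$-modules $C^*(L)\to E$. This is a local equivalence with a local target. Therefore $E$ is the localization of $C^*(L)$, and it becomes an $E_\infty$-algebra under $C^*(L)$. The class $\chi=\iota_2$ is not a zero divisor on $H^*(E)$, so $P^0$ fixes $H\subset H^*(E)$.

The algebra $E_0=E\otimes_B\F$ has cohomology $H\otimes_{\F_p}\F$. By (M2), we have $E_0\simeq C^*(X)$ for a simply connected $p$-complete space $X$ of finite type.

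The kernel of $H^*(E)\to H^*(E_0)$ is $H\otimes\widetilde H^*(K)$. Filter it by the weight in $H^*(K)$. By the Cartan formula
$$P^0(hb)=\sum_iP^{-i}(h)P^i(b),\qquad h\in H,\ b\in\widetilde H^*(K),$$
the operation $P^0$ takes weights $\geq w$ to weights $\geq pw$. Hence it is nilpotent on the kernel in each degree. By Lemma~\ref{lmm:AS}(2), the equivalence $C^*(X)\simeq E_0$ lifts to a map $C^*(X)\to E$. The induced map $C^*(X)\otimes B\to E$ is an equivalence by the graded Nakayama lemma, since both sides have free cohomology.

We have constructed a local equivalence of $B$-algebras $C^*(L)\to C^*(X)\otimes B=B^X$. By~\eqref{eq:R}, it is adjoint to a map $X\to\RR(L)$, which is an equivalence by Lemmas~\ref{lmm:hartogs} and~\ref{lmm:AS}. Moreover, it is the composite of the map $C^*(L)\to C^*(\LL(X))$ induced by the counit with the map~\eqref{eq:etale}. So the counit is a local equivalence.

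A local equivalence between saturated objects is an equivalence, by the Yoneda lemma. Together with Theorem~\ref{thm:realization}, this gives the equivalence in Theorem~\ref{thm:B}. Finally, on \'etale objects the functor $\RR$ has a fully faithful left adjoint, so it is the localization at the maps which it inverts. By Corollary~\ref{cor:inverts} and the claim about the counit, these are exactly the local equivalences.
\end{proof}

\subsection{Generators and relations}

\begin{lmm}\label{lmm:strict}
For every simplicial set $X$, the natural map $X\otimes K\to\EE(X)$ is a homology isomorphism.
\end{lmm}

\begin{proof}
Let $K^c\to K$ be a cofibrant replacement. Then $X\otimes K$ is the diagonal of the bisimplicial object $[n]\mapsto\coprod_{X_n}K^c$, and $\EE(X)$ is obtained in the same way from $K$. The functor $U^r$ takes coproducts to free products of augmented algebras. As a simplicial vector space, such a free product is a sum of tensor powers of the augmentation ideal. The functors $U^r$ and $\barW$ preserve weak equivalences~\cite[Section~3]{Kon}, and so does the diagonal. The lemma follows.
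\end{proof}

\begin{thm}\label{thm:explicit}
Let $X$ and $Y$ be connected simplicial sets of finite type. Then $\RR(L_\xi\EE(X))\simeq X^\wedge_p$. If $X$ and $Y$ are nilpotent, then conditions (1)--(3) of Theorem~\ref{thm:D} are equivalent.
\end{thm}

\begin{proof}
The first claim follows from Lemma~\ref{lmm:strict} and Proposition~\ref{prop:realization} with $L=K$. By~\eqref{eq:tensor}, the functors $L_\xi\EE$ and $\LL$ invert homology isomorphisms. So (1) implies (2) and (3).

For the converses, it suffices to correct a given equivalence so that it preserves polarizations, and then to apply $\RR$. In case (2), the group $H^2(Y\otimes K)=H^2(K)$ is spanned by $\chi$, and we correct by a scalar automorphism of $K$.

In case (3), the equivalence takes the polarization of $\LL(X)$ to a class $\chi'\in H^2(\LL(Y))=H^2(Q)$. This class is not nilpotent, since the polarization of $\LL(X)$ maps to $\iota_2$ under $H^*(\LL(X))\to H^*(Q)\to H^*(K)$. By Theorem~\ref{thm:nil} with $y=z=\chi'$, we get $q(\chi')\neq0$.

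So the $E_\infty$-map $\alpha\colon B\to B$ which corresponds to $\chi'$ sends $\iota_2$ to a non-zero multiple of itself. By Theorem~\ref{thm:priddy}, it is an equivalence. Composition with $\alpha$ is an automorphism of the functor $T$, so it is induced by an automorphism $u$ of $Q$ with $u^*\chi=\chi'$. We correct by $Y\otimes u$.
\end{proof}

\begin{rmk}
We do not know whether $Q$ can be replaced by $K$ in Theorem~\ref{thm:A}, that is, whether the explicit functor $L_\xi\EE$ is itself fully faithful on connected $p$-complete spaces of finite type. This would be a form of the Sullivan conjecture for restricted Lie algebras. We also have not removed the finite type hypothesis, as was done for coalgebras in~\cite{BB}.
\end{rmk}

\end{document}
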